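\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\m}{\mathsf m}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Regular subfactors of lattice von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

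\begin{abstract}
We prove that the von Neumann algebra of a lattice in $\PSL_n(\mb R)$, $n\geqslant 3$, is not a cocycle crossed product of an infinite-dimensional algebra by an infinite group. We deduce that each of its regular subfactors is finite-dimensional or has finite index. This answers a question of Alekseev and Brugger for these lattices, in particular for $\PSL_n(\mb Z)$.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with regular subalgebras of the II$_1$ factors associated with higher rank lattices. By the normal subgroup theorem of Margulis \cite{Ma}, every nontrivial normal subgroup of a lattice $\Gamma$ in a center-free simple Lie group of higher rank has finite index. The operator algebraic counterpart of a normal subgroup is a regular subfactor, that is, one whose normalizing unitaries generate the ambient algebra. Alekseev and Brugger \cite[Section 3]{AB} asked whether every regular subfactor of $L\Gamma$ is trivial or of finite index. Since unital matrix subalgebras are always regular, ``trivial'' has to mean finite-dimensional. Our goal is to answer this question for all lattices in $\PSL_n(\mb R)$, $n\geqslant3$.

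Subfactors normalized by the canonical copy of $\Gamma$ were treated in \cite{AB}, using Peterson's proof of character rigidity \cite{Pe}. Kalantar and Panagopoulos \cite{KP} then showed that all $\Gamma$-invariant subalgebras come from normal subgroups. The difficulty in general is that the normalizer need not have anything to do with $\Gamma$. More recently, the finite index bimodules of $L\Gamma$ were classified in \cite{OA}, which proves Connes' rigidity conjecture for these lattices. A regular subfactor of infinite index, however, need not produce any nontrivial bimodule of finite index. What it produces is a decomposition of the following kind.

\begin{Def*}
A II$_1$ factor $M$ is a cocycle crossed product $N\rtimes\Lambda$ if it is generated by a von Neumann subalgebra $N$ and unitaries $(w_\lambda)_{\lambda\in\Lambda}$ normalizing $N$, such that $w_\lambda w_{\lambda'}\in Nw_{\lambda\lambda'}$ and $E_N(w_\lambda)=0$ for $\lambda\neq e$.
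\end{Def*}

Fern\'andez Quero, Ioana and Tan \cite{FIT} used amalgamated free products to construct II$_1$ factors without nontrivial crossed product decompositions. Our main result rules out such decompositions for the classical lattice factors, with no assumption on $N$, on $\Lambda$ or on the cocycle action.

\begin{ThmA}[Theorem \ref{thm:crossed}]\label{A}
Let $n\geqslant3$ and let $\Gamma<\PSL_n(\mb R)$ be a lattice. If $L\Gamma$ is a cocycle crossed product $N\rtimes\Lambda$, then $N$ is finite-dimensional or $\Lambda$ is finite.
\end{ThmA}

This already covers irreducible regular subfactors. To dispose of the relative commutant we use the main theorem of \cite{OA}, which is needed nowhere else in the paper.

\begin{ThmA}[Theorem \ref{thm:regular}]\label{B}
Let $n\geqslant3$ and let $\Gamma<\PSL_n(\mb R)$ be a lattice. Every regular subfactor of $L\Gamma$ is finite-dimensional or has finite index.
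\end{ThmA}

We do not settle the question for lattices in the other simple Lie groups.

A crossed product decomposition gives an embedding $L\Gamma\to L\Gamma\vt L\Lambda$, and hence a von Neumann coupling of $\Gamma$ with itself in the sense of Ishan, Peterson and Ruth \cite{IPR}. Most of our work goes into finding an equivariant copy of $L^\infty(\PGL_n(\mb R))$ in this coupling. For commutative couplings this is Furman's theorem \cite{Fu}, see also \cite{BFS}. The plan of constructing operator valued measures on flag varieties, counting singular value gaps, and proving that the measures are projection valued and commute is the one followed in \cite{OA} for finite index bimodules. We carry it out for couplings, by induction on $n$, without using results from that paper. The main analytic point is the case $n=2$. There a compactness property of ergodic actions, reminiscent of the finite multiplicity theorem of \cite{HLS}, forces a boundary measure to be central.

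\section{Preface and notations}

Von Neumann algebras have separable preduals and actions on them are continuous. Given $n\geqslant2$, we use the following notations:
\begin{itemize}
\item $G=\SL_n(\mb R)$ and $H=\PGL_n(\mb R)$;
\item $L_m\leqslant G$ is the upper left copy of $\SL_m(\mb R)$;
\item $\mb P$ is the projective space of $\mb R^n$, $\mb P^*$ is the space of hyperplanes and $B$ is the space of full flags;
\item $s_1(h)\geqslant\dots\geqslant s_n(h)$ are the singular values of $h$, and $r_i=s_{i+1}/s_i$.
\end{itemize}

Let $\bar H$ be the closure of $H$ in $\prod_{i=1}^{n-1}\mb P(\mathrm{End}\,\Lambda^i\mb R^n)$, see \cite{DP}. Left and right translations and the functions $r_i$ extend continuously to $\bar H$. For $I\subseteq\{1,\dots,n-1\}$, the \emph{stratum} $\Sigma_I$ is the set where $r_i$ vanishes exactly for $i\in I$. It is invariant on both sides, and $\Sigma_\emptyset=H$. Cutting after each $i\in I$ divides $\{1,\dots,n\}$ into \emph{blocks}. For a set $J$ of blocks, let $Y_{I,J}$ be the space of flags of type $I$ with a conformal structure on each graded piece indexed by $J$. Taking limits of the images of the unit ball defines a left equivariant map $\Sigma_I\to Y_{I,J}$. The underlying flag is unchanged by right translations.

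Let $\sigma$ be an action of $H$ on a von Neumann algebra $\mc M$. An \emph{observable} on a locally compact $H$-space $Z$ is an equivariant positive map $\Theta\colon C_0(Z)\to\mc M$. We extend it to bounded Borel functions and treat it as an operator valued measure, which can be restricted and pushed forward. It is \emph{sharp} if it is projection valued with total mass $1$. We need two standard facts.

\begin{enumerate}
\item[(F1)] If $\mc M^H=\mb C$ and there is a sharp observable on $H$, then it identifies $\mc M$ with $L^\infty(H)$. Indeed, by Landstad's characterization of dual actions, $\mc M$ is generated by $\mc M^H$ and this copy of $L^\infty(H)$ \cite[Chapter II]{NT}.
\item[(F2)] If there is a central sharp observable on $H/H_0$, then $\mc M$ is the algebra of bounded measurable $H_0$-equivariant maps from $H$ to a von Neumann algebra $\mc E$, the \emph{fibre} \cite[Theorem 10.5]{Ta}. We have $\mc M^H=\mc E^{H_0}$, and an action which commutes with $H$ and fixes the observable comes from an action on $\mc E$. Elements with norm continuous $H$-orbit are continuous maps, so they can be evaluated at the identity.
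\end{enumerate}

We will often use the Howe--Moore theorem \cite{HM}: in a unitary representation of $\SL_m(\mb R)$, the operators of a sequence going to infinity converge weakly to the projection onto the fixed vectors.

\section{Observables at infinity}

\begin{Def}
An $H$-\textbf{system} is a von Neumann algebra $\mc M$ with an action $\sigma$ of $H$ and a faithful normal tracial state $\tau$ on $\mc A=\mc M^H$, such that the operator valued weight $\mc I(x)=\int_H\sigma_h(x)\,dh$ satisfies $\mc I(x_0)=1$ for some $x_0\in\mc M_+$. A \textbf{symmetry} is an automorphism of $\mc M$ which commutes with $\sigma$ and preserves $\tau$.
\end{Def}

The weight $\varphi=\tau\circ\mc I$ is normal, faithful and semifinite. It is preserved by $\sigma$ and by all symmetries. We call the system \emph{tracial} if $\varphi$ is a trace.

\begin{Def}
A \textbf{coupling} is an $H$-system with an action $\beta$ of $G$ by symmetries such that
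\begin{enumerate}
\item[(C1)] $\mc A^G=\mb C$;
\item[(C2)] no nonzero observable on $B$ is fixed by $L_2$.
\end{enumerate}
\end{Def}

Here and below, subgroups of $G$ act through $\beta$. By Howe--Moore, (C1) gives $\mc A^T=\mb C$ for every closed noncompact $T\leqslant G$. Condition (C2) also excludes nonzero $L_2$-fixed observables on $H$, and on $Y_{I,J}$ when $J$ contains all blocks of size at least $2$. Indeed, rotation invariant measures give equivariant maps from these spaces to $\mathrm{Prob}(B)$.

The aim of Sections 3--5 is the following result.

\begin{Thm}\label{thm:taut}
Let $\mc M$ be a coupling. Assume that $\mc A=\mb C$, or that $n\geqslant3$ and $\mc M$ is tracial. Then there is a sharp observable $P$ on $H$ such that
\[
\beta_gP(E)=P(E\alpha(g)^{-1}),\qquad g\in G,
\]
where $\alpha\colon G\to H$ is induced by $g\mapsto g$ or by $g\mapsto(g^{\mathsf T})^{-1}$.
\end{Thm}

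We begin with a criterion for (C2), a variant of Ozawa's argument for solidity \cite{Oz}.

\begin{Lemma}\label{lem:amenable}
If a group of symmetries of an $H$-system fixes a nonzero observable $\Phi$ on $B$, then it preserves a state on $\mc M$.
\end{Lemma}
\begin{proof}
Let $\mc Q$ be the fixed point algebra of the group. The self-dual Hilbert $\mc Q$-module associated with $\Phi$ embeds into the module of bounded columns over $\mc Q$ \cite{Pa}. Thus there are columns $v(f)$, linear in $f\in C(B)$, with $v(f)^*v(f')=\Phi(\bar ff')$. For $\zeta\in C_c(B\times H)$ put $\zeta^h(b)=\zeta(hb,h)$, $\|\zeta\|^2=\sup_b\int|\zeta(b,h)|^2dh$ and
\[
E_\zeta(x)=\int_H\sigma_h\big(v(\zeta^h)^*(x\otimes1)v(\zeta^h)\big)\,dh,\qquad x\in\mc M.
\]
These completely positive maps commute with the given symmetries. We have $E_\zeta(1)=\Phi(\int|\zeta(\cdot,h)|^2dh)$, and $\sigma_kE_\zeta=E_{k\zeta}$ for the diagonal action on $B\times H$. By the Cauchy--Schwarz inequality,
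\[
\|E_\zeta-E_{\zeta'}\|\leqslant\|\Phi\|(\|\zeta\|+\|\zeta'\|)\|\zeta-\zeta'\|.
\]
The action $H\curvearrowright B$ is topologically amenable \cite{AD}, so there are $\zeta_i$ with $\int|\zeta_i(b,h)|^2dh=1$ for all $b$ and $\|k\zeta_i-\zeta_i\|\to0$ for all $k$. A cluster point $E$ of the $E_{\zeta_i}$ maps $\mc M$ into $\mc A$ and $1$ to $\Phi(1)$. Hence $\tau\circ E$ is a nonzero invariant positive functional.
\end{proof}

Our observables will be obtained as limits. Let $\m$ be a mean, that is, a finitely additive probability measure, on the set of symmetries. For $x\in\mc M_+$ with $\mc I(x)$ bounded, define an observable on $\bar H$ by
\[
\Theta^x_\m(f)=\int\!\!\int_Hf(h)\,\sigma_h\gamma(x)\,dh\,d\m(\gamma),\qquad f\in C(\bar H).
\]
We abbreviate $\Theta_\m=\Theta_\m^{x_0}$; it has total mass $1$. Call a normal state $\omega$ on $\mc M$ \emph{bounded} if $\omega|_{\mc A}\leqslant C\tau$ for some $C$. Cutting an arbitrary normal state by functions of its density on $\mc A$ shows that bounded states separate points and that there is a faithful one.

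\begin{Lemma}\label{lem:independent}
If $f$ is a bounded right invariant Borel function on $\bar H$, then $\Theta^x_\m(f)$ depends on $x$ only through $\mc I(x)$. In particular, if $\m$ is carried by the centralizer of a symmetry $\gamma$, then $\gamma$ fixes $\Theta_\m(f)$.
\end{Lemma}
\begin{proof}
Let $f\geqslant0$ and let $\omega$ be a bounded state. The positive functional $x\mapsto\omega(\Theta^x_\m(f))$ is dominated by a multiple of $\varphi$. It is therefore given by a positive operator in the commutant of $\mc M$ on $L^2(\mc M,\varphi)$, which corresponds under the modular conjugation to some $z\in\mc M_+$. Replacing $x$ by $\sigma_k(x)$ amounts to a right translation of $f$. So the functional is $\sigma$-invariant and $z\in\mc A$. As $\mc A$ lies in the centralizer of $\varphi$, the functional equals $\varphi(z^{1/2}xz^{1/2})=\tau(z\,\mc I(x))$. For the last assertion, note that $\gamma\Theta_\m=\Theta_\m^{\gamma(x_0)}$.
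\end{proof}

We now use the action of $G$ to restrict the strata which can carry mass. On the symmetric space of conformal structures on $\mb R^d$ fix, for each $d$, a strictly positive radial function of $L^2$-norm one. This assigns to each $y\in Y_{I,J}$, equivariantly, a unit vector $e_y$ in the $L^2$-space of the fibre of $Y_{I,J}\to Y_{I,\emptyset}$ through $y$. Let $o(y)$ be the point of that fibre induced by the standard inner product, and put $\kappa_J(y)=\langle e_y,e_{o(y)}\rangle$. Pulled back to $\Sigma_I$, this is a product over the blocks in $J$ of functions of the $r_i$ interior to the block. The same formula defines a continuous function $\kappa_J\geqslant0$ on $\bar H$, which is positive exactly where all these $r_i$ are.

\begin{Lemma}\label{lem:coefficient}
Let $\mc M$ be a coupling, $\omega$ a bounded state and $2\leqslant k\leqslant n$. Let $\Theta$ be an observable on $Y_{I,J}$ whose push-forward $\Phi$ to $Y_{I,\emptyset}$ is fixed by $L_k$. Then $\omega(\beta_g\Theta(\kappa_J))$ converges as $g\to\infty$ in $L_k$. If the limit is not zero, then $L_k$ fixes a nonzero observable on $Y_{I,J}$.
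\end{Lemma}
\begin{proof}
Let $\mc S$ be the space of continuous sections of the bundle of $L^2$-spaces of the fibres over $Y_{I,\emptyset}$. Let $\mc X$ be the self-dual completion of $\mc S\odot\mc M$ for the inner product $\langle F\otimes a,F'\otimes a'\rangle=a^*\Phi(\langle F,F'\rangle)a'$. The group $H$ acts diagonally on $\mc X$, and $L_k$ acts on the second factor. For $F_i\in\mc S$ put $u_i(y)=\langle e_y,F_i\rangle$. We have the matrix inequalities
\[
[\Theta(u_i)^*\Theta(u_j)]\leqslant\|\Theta\|\,[\Theta(\bar u_iu_j)]\leqslant\|\Theta\|\,[\Phi(\langle F_i,F_j\rangle)].
\]
So there is a vector $\xi\in\mc X^H$ with $\langle\xi,F\otimes a\rangle=\Theta(y\mapsto\langle e_y,F\rangle)a$. It satisfies
\[
\omega(\beta_g\Theta(\kappa_J))=\omega(\langle g\xi,e_o\otimes1\rangle).
\]
On $\mc X^H$ the inner product takes values in $\mc A$. Composing it with $\tau$ gives a continuous unitary representation of $L_k$. Since $\omega$ is bounded, the right hand side is a matrix coefficient of this representation, and it converges by Howe--Moore. If the limit is not zero, a weak$^*$ cluster point $\zeta\in\mc X^H$ of the vectors $g\xi$ is nonzero and $L_k$-fixed. The algebra $C_0(Y_{I,J})$ acts nondegenerately on $\mc S$ by multiplication, and $f\mapsto\langle\zeta,f\zeta\rangle$ is the required observable.
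\end{proof}

\begin{Prop}\label{prop:blocks}
Let $\mc M$ be a coupling, $2\leqslant m\leqslant n$, and let $\m$ be a mean on the symmetries commuting with $L_m$. Then $\Theta_\m$ is carried by the strata which have a block of size at least $m$.
\end{Prop}
\begin{proof}
Fix a faithful bounded state $\omega$. For $2\leqslant k\leqslant m$, let $(*_k)$ be the following assertion: there are a mean $\m$ on the symmetries commuting with $L_k$, a set $I$, and a set $J$ of blocks containing all blocks of size at least $k$, such that
\[
c_J=\lim_{L_k\ni g\to\infty}\omega\big(\beta_g\Theta_\m(1_{\Sigma_I}\kappa_J)\big)>0.
\]
Such limits exist by Lemmas \ref{lem:independent} and \ref{lem:coefficient}. If the proposition fails, then $(*_m)$ holds with $J=\emptyset$. On the other hand, $(*_2)$ contradicts (C2) by Lemma \ref{lem:coefficient}. It remains to show that $(*_k)$ implies $(*_{k-1})$ for $k\geqslant3$.

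Enlarge $J$ to be maximal with $c_J>0$; it then contains all blocks of size one. Choose $b_i\to\infty$ in the centralizer of $L_{k-1}$ in $L_k$. Along a free ultrafilter, let $\m'=\lim\beta_{b_i}\m$ and let $\Theta'$ be the limit on $C(\bar H)$ of the observables $\beta_{b_i}\Theta_\m(1_{\Sigma_I}\,\cdot\,)$. Then $\Theta'\leqslant\Theta_{\m'}$, and $\Theta'$ is carried by the strata $\Sigma_{I'}$ with $I'\supseteq I$. For $g\in L_{k-1}$ and every block $j\notin J$ we have
\[
\omega(\beta_g\Theta'(\kappa_J))=c_J,\qquad\omega(\Theta'(\kappa_{J\cup\{j\}}))=0.
\]
Hence $\Theta'(\kappa_J\,\cdot\,)$ is carried by those $\Sigma_{I'}$ in which the blocks from $J$ are intact and every other block of $I$ has been cut. Summing over these $I'$, we get
\[
\sum_{I'}\omega\big(\beta_g\Theta_{\m'}(1_{\Sigma_{I'}}\kappa_J)\big)\geqslant c_J,\qquad g\in L_{k-1}.
\]
One of the summands has a positive limit. Its blocks outside $J$ have size at most $k-2$, which proves $(*_{k-1})$.
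\end{proof}

\begin{Cor}\label{cor:tracial}
If $\mc M$ is a coupling with $\mc A=\mb C$, then the centralizer of $\varphi$ is a tracial coupling.
\end{Cor}
\begin{proof}
The modular automorphisms of $\varphi$ are symmetries commuting with $G$. Let $\m$ be an invariant mean on the modular group. Then $\Theta_\m$ takes values in the centralizer, and it is carried by $H$ by Proposition \ref{prop:blocks}. For $f\in C_c(H)_+$ of integral one we get $\mc I(\Theta_\m(f))=1$. Conditions (C1) and (C2) pass to invariant subalgebras.
\end{proof}

Thus it suffices to prove Theorem \ref{thm:taut} for tracial couplings.

\section{Ergodic actions of $\PGL_2(\mb R)$}

In this section $n=2$ and $\mc M$ is a tracial coupling with $\mc A=\mb C$. We view $H$ as the isometry group of the Poincar\'e disc $\mb D$, with boundary circle $B$, and put $\ell(s)=d(0,s0)$. Let $\mc H=L^2(\mc M,\varphi)$ and $\mathfrak n=\mc M\cap\mc H$. We write $U_s$ for the unitary induced by $\sigma_s$, and $R_a$ for right multiplication by $a\in\mc M$. Since $\mc I=\varphi(\cdot)1$, we have
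\begin{equation}\label{eq:galois}
\int_H\|\sigma_s(y)\xi\|^2ds=\|y\|_2^2\|\xi\|^2,\qquad y\in\mathfrak n,\ \xi\in\mc H.
\end{equation}

\begin{Lemma}\label{lem:compact}
For $a\in\mathfrak n$ and $f\in C_c(H)$ the operator $R_aU(f)$ is compact. If $X_k\in\mc M$ converges weakly and $\sup_k\|\sigma_s(X_k)-X_k\|\to0$ as $s\to e$, then $X_k$ converges strongly.
\end{Lemma}
\begin{proof}
As in \eqref{eq:galois}, the formula $y'\otimes y\mapsto(s\mapsto y'\sigma_s(y))$ defines an isometry $\mc H\otimes\mc H\to L^2(H,\mc H)$. So the bilinear form
\[
\varphi(y'\,R_aU(f)y)=\int f(s)\,\varphi(y'\sigma_s(y)a)\,ds
\]
extends continuously to $\mc H\otimes\mc H$, which means that $R_aU(f)$ is Hilbert--Schmidt. For $a,a'\in\mathfrak n$ the vectors $X_ka'$ are uniformly approximated by $U(f)X_ka'$, with $f$ in an approximate identity. Hence the sequence $X_ka'a$ is precompact in $\mc H$. The products $a'a$ are total.
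\end{proof}

Compactness will be used through the following substitute for a Poincar\'e inequality. Given a $*$-algebra $\mc B$ of bounded operators, call a sequence of bounded operators $W_k$ \emph{almost central} if $[W_k,b]\to0$ weakly for all $b\in\mc B$. We stress that $\|W_k\|$ may be unbounded.

\begin{Lemma}\label{lem:poincare}
Let $\mc B\subseteq B(\mc K)$ be a $*$-algebra whose compact elements act nondegenerately. There are a conditional expectation $E\colon B(\mc K)\to\mc B'$ and a dense subspace $\mc V\subseteq\mc K$, invariant under the unitaries normalizing $\mc B$, with the following property. For every almost central sequence $W_k$ and every $\xi\in\mc V$, both $(W_k-E(W_k))\xi$ and $(W_k-E(W_k))^*\xi$ tend to $0$ weakly.
\end{Lemma}
\begin{proof}
The compact elements of $\mc B$ are dense in the ideal $\mc J$ of compact elements of $C^*(\mc B)$. Write $\mc K=\bigoplus_i\mc K_i\otimes\mb C^{m_i}$, where $\mc J$ is the direct sum of the algebras of compact operators on the $\mc K_i$. Then $\mc B'=\prod_i1\otimes M_{m_i}(\mb C)$.

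Let $\mc B_1$ be the set of $b\in C^*(\mc B)$ such that $[W_k,b]\to0$ weakly for every almost central sequence. It is a $*$-algebra containing $\mc B$. If $c\in\mc B$ is compact and self-adjoint, then its eigenprojections for nonzero eigenvalues lie in $\mc B_1$. This follows from the Riesz formula, the identity $[W,(\zeta-c)^{-1}]=(\zeta-c)^{-1}[W,c](\zeta-c)^{-1}$ and dominated convergence. For a finite rank projection $e\in\mc B_1$ we have $e\mc Be=e\mc Je$ by finite dimensionality. Therefore $\mc B_1$ contains a minimal projection $e_i$ of each summand of $\mc J$.

Define $E(W)\in\mc B'$ by $E(W)e_i=e_iWe_i$, and let $\mc V$ be the span of the ranges of the finite rank elements of $\mc B_1$. By finite dimensionality again, a finite rank projection $e\in\mc B_1$ lies in the span of the sets $e\mc Be_i\mc Be$. So $\mc V$ is the span of the vectors $be_i\xi_0$ with $b\in\mc B_1$ and $\xi_0\in\mc K$, and in particular it is dense. Finally,
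\[
(W_k-E(W_k))be_i\xi_0=[W_k,be_i]e_i\xi_0\to0
\]
weakly. The same applies to the almost central sequence $W_k^*$.
\end{proof}

\begin{Prop}\label{prop:sharp}
There is a sharp observable $\Psi$ on $B$ which is fixed by the upper triangular subgroup of $G$. Moreover, $G$ has no nonzero fixed vector in $\mc H$.
\end{Prop}
\begin{proof}
For $x\in L^1(\mc M)_+$ of trace one, $\Theta^x(f)=\int f(s0)\sigma_s(x)\,ds$ is an observable of mass $1$ on $\bar{\mb D}$, and $x\mapsto\Theta^x$ is Lipschitz in norm. If $G$, as a discrete group, had almost invariant unit vectors $\xi_i\in\mc H$, then a cluster point of $\Theta^{\xi_i\xi_i^*}$ would be $G$-fixed. Composing it with the harmonic extension $C(B)\to C(\bar{\mb D})$ would contradict (C2). Hence there is a finite symmetric set $F\subset G$ such that the average of $\beta_g$ over $g\in F$ has norm $\rho<1$ on $\mc H$. This gives the second assertion.

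Apply Lemma \ref{lem:poincare} to the $*$-algebra generated by the $R_a$ and the $U(f)$, whose commutant is $\mc A=\mb C$. Fix a unit vector $\xi\in\mc V$, and put $x=\xi\xi^*$ and $\Theta=\Theta^x$. Let $h_k=\min(d(0,\cdot)/k^2,1)$. For arbitrary $y_k\in L^1(\mc M)_+$ of trace one, the operators
\[
W_k=k\int h_k(s0)\,\sigma_{s^{-1}}(y_k)\,ds
\]
satisfy $\|\sigma_t(W_k)-W_k\|\leqslant\ell(t)/k$, so they are almost central. Since $\beta_g\xi\in\mc V$ and $E(W_k)$ is scalar,
\[
k\,\varphi\big(y_k(\beta_g\Theta(h_k)-\Theta(h_k))\big)=\varphi\big(W_k(\beta_g(x)-x)\big)\to0.
\]
Thus $\|\beta_g\Theta(h_k)-\Theta(h_k)\|=o(1/k)$ for each $g\in G$. As $\Theta(h_k)\to0$ strongly, we conclude that
\begin{equation}\label{eq:speed}
\beta_{g_k}\Theta(h_k)\to0\text{ strongly whenever }g_k\in F^k.
\end{equation}

Let $f,f'\colon\bar{\mb D}\to[0,1]$ be continuous functions whose supports have no common point in $B$. Let $f_k,f_k'$ be their restrictions to the ball of radius $k^2$ about $0$, and put $Z_k=\Theta(f_k)\Theta(f_k')$. Then
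\[
\|Z_k\|_2^2\leqslant\int_H\Big(\int_Hf_k(s0)f_k'(st0)\,ds\Big)\varphi(x\sigma_t(x))\,dt\leqslant Ck^2.
\]
Indeed, $\varphi(x\sigma_t(x))\,dt$ is a probability measure. If the inner integrand is not zero, then the segment from $s0$ to $st0$ passes within bounded distance of $0$. So $s^{-1}0$ lies in a bounded neighbourhood of the segment from $0$ to $t0$, whose length is at most $2k^2$.

Let $g_k$ be the simple random walk with steps in $F$, and let $\zeta\in L^1\cap L^2$ be positive with full support. The expectation of $\varphi(\zeta\,\beta_{g_k}(Z_k^*Z_k))$ is $O(k\rho^k)$, which is summable. So almost surely $\beta_{g_k}(Z_k)\to0$ strongly, and by \eqref{eq:speed} the products $\beta_{g_k}\Theta(f)\,\beta_{g_k}\Theta(f')$ tend to $0$ weakly. Fix a trajectory which works for a countable dense set of pairs $(f,f')$, and pass to a subsequence along which $\beta_{g_k}\Theta$ converges to an observable $\Psi$ on $\bar{\mb D}$. The convergence is strong by Lemma \ref{lem:compact}, so $\Psi(f)\Psi(f')=0$ for all such pairs. Thus $\Psi$ is carried by $B$ and is sharp. In particular $g_k\to\infty$.

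Using the Cartan decomposition, passing to a further subsequence and translating $x$ and $\Psi$ by rotations, we may assume that $g_k=\diag(e^{t_k},e^{-t_k})$ with $t_k\to+\infty$. By Lemma \ref{lem:independent} and norm continuity, $\beta_{g_k}\Theta^{x'}\to\Psi$ for every $x'\in L^1(\mc M)_+$ of trace one. If $g$ is upper triangular, then $g_k^{-1}gg_k$ converges to some $g'$, and $\beta_g\Psi=\lim\beta_{g_k}\Theta^{\beta_{g'}(x)}=\Psi$.
\end{proof}

\begin{Prop}\label{prop:central}
The observable $\Psi$ takes values in the center of $\mc M$.
\end{Prop}
\begin{proof}
Fix disjoint closed arcs $A_1,A_2\subset B$ and let $\mc Y$ be the span of the elements $y_1^*y_2$ with $y_i\in\mathfrak n\Psi(A_i)$. It is enough to prove that $\mc Y=0$, since then $\Psi(A_1)\mc M\Psi(A_2)=0$.

Let $j_s(v)\in\mb R^\times$ be the signed derivative of $s^{-1}$ at $v\in B$. With $p_s=s0$ we have $|j_s(v)|=(1-|p_s|^2)/|v-p_s|^2$. Fix a unitary character $\chi$ of $\mb R^\times$, with $\chi(t)=t^{i\lambda}$ for $t>0$. Constants $C_\chi$ below are $O(1+\lambda^2)$. The unitaries $w_s=\Psi(\chi\circ j_s)$ are norm continuous in $s$, and $U'_s=w_sU_s$ is a representation of $H$. A partition of unity and Lemma \ref{lem:compact} show that $R_aU'(f)$ is compact for $a\in\mathfrak n$. Hence Lemma \ref{lem:poincare} applies to the $*$-algebra $\mc B$ generated by the $R_a\oplus R_a$ and the $U(f)\oplus U'(f)$. The first summand is irreducible and all multiplicities are finite. So the space of intertwiners from the first summand to the second,
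\[
\mc T_\chi=\{T\in\mc M: w_s\sigma_s(T)=T\text{ for all }s\in H\},
\]
is finite-dimensional. The upper triangular subgroup of $G$ acts isometrically on it, and therefore its unipotent radical $N_0$ acts trivially.

For a Borel family $F=(F_s)_{s\in H}$ of functions on $B$, let $\|F\|_*$ be the best constant in
\[
\Big(\int_H\|\sigma_s(y)\Psi(\bar F_s)\xi\|^2ds\Big)^{1/2}\leqslant\|F\|_*\|y\|_2\|\xi\|.
\]

\begin{Claim}\label{claim:bound}
We have $\|1_{\ell(s)\leqslant r}\,\chi(j_s(v))\|_*\leqslant C_\chi(1+r)$ and $\|(v-p_s)\chi(j_s(v))\|_*\leqslant C_\chi$.
\end{Claim}
\begin{proof}[Proof of Claim]
Suppose first that each $F_s$ is supported in an arc of length $\delta$, with $|F_s|\leqslant1$ and $|F_s''|\leqslant\delta^{-2}$. Cover $B$, with bounded overlap, by arcs $A$ of length $\min(3\delta,2\pi)$ so that each support lies in one of them, say $A(s)$. Fourier expansion on this arc gives $\bar F_s=\sum_mc_m(s)e_{A(s),m}$, where $|e_{A,m}|=1_A$ and $|c_m(s)|\leqslant C/(1+m^2)$. By \eqref{eq:galois},
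\[
\int_H\|\sigma_s(y)\Psi(e_{A(s),m})\xi\|^2ds\leqslant\|y\|_2^2\sum_A\|\Psi(A)\xi\|^2\leqslant C\|y\|_2^2\|\xi\|^2.
\]
So $\|F\|_*$ is bounded independently of $\delta$. Now $\chi(j_s(v))$ is $|v-p_s|^{-2i\lambda}$ times a scalar of modulus one. Decompose it by a smooth dyadic partition of unity in $|v-p_s|$. The piece at scale $2^{-k}$ has norm at most $C_\chi$, and at most $C_\chi2^{-k}$ after multiplication by $v-p_s$. As $|v-p_s|\geqslant e^{-\ell(s)}$, only $O(1+r)$ scales occur when $\ell(s)\leqslant r$.
\end{proof}

Let $z=\Psi(v\mapsto v)$, a unitary in $\mc M$.

\begin{Claim}\label{claim:converge}
For $y\in\mc Y$ and $\xi,\xi'\in\mc H$ we have $\int_H|\langle\xi',w_s[z,\sigma_s(y)]\xi\rangle|\,ds\leqslant C_\chi\|\xi\|\|\xi'\|$, where the constant also depends on $y$.
\end{Claim}
\begin{proof}[Proof of Claim]
Let $y=y_1^*y_2$, let $\xi,\xi'$ be unit vectors, and write $[z,\sigma_s(y)]=(z-p_s)\sigma_s(y)-\sigma_s(y)(z-p_s)$. The first term is controlled by \eqref{eq:galois}, the second estimate of Claim \ref{claim:bound} and the Cauchy--Schwarz inequality. The second term contributes
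\[
\big\langle\sigma_s(y_1)w_s^*\xi',\ \sigma_s(y_2)(z-p_s)\xi\big\rangle.
\]
Write $H=H_1\cup H_2$, where on $H_i$ the Euclidean distance from $s^{-1}0$ to $A_i$ is bounded below.

For $s\in H_1$ we use $\sigma_s(y_1)w_s^*=\sigma_s(y_1\Psi(\chi\circ j_{s^{-1}}))$. On $A_1$ the function $\chi\circ j_{s^{-1}}$ has $C^2$-norm at most $C_\chi$, so there it equals $\sum_mc_m(s)v^m$ with $|c_m(s)|\leqslant C_\chi/(1+m^2)$. By \eqref{eq:galois}, both vectors in the inner product are square integrable over $H_1$, with the required bound.

For $s\in H_2$ we use the identity $|sv-p_s|\,|v-s^{-1}0|=1-|p_s|^2$. It gives $\|\sigma_s(y_2)(z-p_s)\|\leqslant Ce^{-\ell(s)}$. The shell $k\leqslant\ell\leqslant k+1$ has measure $O(e^k)$. By the first estimate of Claim \ref{claim:bound}, its part in $H_2$ contributes at most $C_\chi(1+k)e^{-k/2}$, which is summable.
\end{proof}

We can thus define $D_\chi(y)=\int_Hw_s[z,\sigma_s(y)]\,ds\in\mc M$.

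\begin{Claim}
For every $y\in\mc Y$ we have $D_\chi(y)\in[z,\mc T_\chi]$.
\end{Claim}
\begin{proof}[Proof of Claim]
Let $y=y_1^*y_2$. Put $\phi_k(s)=\max(0,\min(1,2-\ell(s)/k))$ and $W_k=\int\phi_k(s)w_s\sigma_s(y)\,ds$. Then
\[
U_t'W_kU_t^*-W_k=\int\big(\phi_k(t^{-1}s)-\phi_k(s)\big)w_s\sigma_s(y)\,ds.
\]
By Claim \ref{claim:bound}, the matrix coefficient of this operator at $\xi,\xi'$ is at most
\[
\frac{\ell(t)}k\,C_\chi(1+2k+\ell(t))\,\|y_1\|_2\|\xi'\|\Big(\int_{\ell(s)\geqslant k-\ell(t)}\|\sigma_s(y_2)\xi\|^2ds\Big)^{1/2}.
\]
This tends to $0$, uniformly for $t$ in compact sets. Viewed as operators from the first summand to the second, the $W_k$ are therefore almost central for $\mc B$. Lemma \ref{lem:poincare} gives $T_k\in\mc T_\chi$ such that $\langle\xi',[z,W_k-T_k]\xi\rangle\to0$ for $\xi$ and $\xi'$ in dense subspaces. By Claim \ref{claim:converge}, $[z,W_k]\to D_\chi(y)$ weakly. The claim follows because $[z,\mc T_\chi]$ is finite-dimensional.
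\end{proof}

The group $N_0$ preserves $\mc Y$ and fixes $\Psi$ and $\mc T_\chi$ pointwise. Let $u\in N_0$, $y\in\mc Y$ and $y'=\beta_u(y)-y$. As $\mc Y$ is a bimodule over $\Psi(C(B))$, the last claim gives $D_\chi(\Psi(f_3)y'\Psi(f_4))=0$ for all $\chi$ and all $f_3,f_4\in C(B)$. By Fourier inversion and Claim \ref{claim:converge}, we may replace $\chi$ by any $\phi\in C_c^\infty(\mb R^\times)$. Let $\Pi$ be the representation of $C(B\times B)$ on $\mc H$ given by left and right multiplication with $\Psi$. Multiplying by $\Psi(f_1)$ on the left and by $\Psi(f_2)$ on the right, we obtain
\begin{equation}\label{eq:kernel}
\int_H\Pi(F(s,\cdot,\cdot))\,U_sy'\,ds=0
\end{equation}
for $F(s,v,v')=(v-v')f_1(v)f_2(v')f_3(s^{-1}v)f_4(s^{-1}v')\phi(j_s(v))$. Here we take $f_1,f_2$ with disjoint supports, and likewise $f_3,f_4$. Let $B^{(2)}$ be the space of pairs of distinct points. The map
\[
(s,v,v')\mapsto\big((v,v'),(s^{-1}v,s^{-1}v'),j_s(v)\big)
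\]
is a homeomorphism $H\times B^{(2)}\to B^{(2)}\times B^{(2)}\times\mb R^\times$. By the Stone--Weierstrass theorem, \eqref{eq:kernel} holds for all $F\in C_c(H\times B^{(2)})$. Taking an approximate identity in $s$ times a function equal to $1$ on $A_1\times A_2$ gives $y'=0$.

So $y\in\mc H$ is fixed by $N_0$, hence by $G$ by Howe--Moore. It vanishes by Proposition \ref{prop:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:taut} for $n=2$]
By Corollary \ref{cor:tracial} we may assume that $\mc M$ is tracial. Write its center as $L^\infty(\Omega)$. The $G$-translates of $\Psi$ correspond to $H$-equivariant maps $\psi_p\colon\Omega\to B$, indexed by $p\in\mb P$. By ergodicity, two of these maps agree either almost everywhere or almost nowhere. If the former happened for two distinct indices, then by $2$-transitivity $\Psi$ would be $G$-fixed, contradicting (C2). The group $H$ is simply transitive on triples of distinct points, so three of these maps define a sharp observable on $H$. By (F1), $\mc M=L^\infty(H)$. Its symmetries are right translations, so $\beta$ is given by a continuous homomorphism $G\to H$. This homomorphism is nontrivial by (C2), hence conjugate to the standard one.
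\end{proof}

\section{Couplings in higher rank}

In this section $n\geqslant3$ and $\mc M$ is a tracial coupling. Let $\mc P$ be the space of nonzero positive semidefinite matrices modulo scalars, with the action $p\mapsto hph^{\mathsf T}$, and let $o\in\mc P$ be the identity matrix. We push observables forward along the map $\bar H\to\mc P$ extending $h\mapsto ho$. The set $Y\subset\mc P$ of matrices of rank $n-1$ is the space of hyperplanes with a conformal structure, and its preimage in $\bar H$ is $\Sigma_{\{n-1\}}$. Consider the open set
\[
O=\{(p,p')\in\mc P\times\mc P:\tr(\adj(p)p')>0,\ \tr(\adj(p')p)>0\}.
\]
A pair of points of $Y$ belongs to $O$ exactly when the two hyperplanes are distinct.

\begin{Lemma}\label{lem:pairs}
The action of $H$ on $O$ is proper. For all means $\m,\m'$ and every finite sum $F=\sum f_i\otimes f_i'$ with $f_i,f_i'\in C(\mc P)_+$ we have
\[
\sum_i\varphi\big(\Theta_\m(f_i)\Theta_{\m'}(f_i')\big)\leqslant\sup_{k\in H}\int_HF(ho,hko)\,dh.
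\]
In particular, the left hand side is finite if the support of $F$ lies in $O$.
\end{Lemma}
\begin{proof}
Normalize traces and $|\det h|$ to be $1$. Suppose that $(p,p')$ and $(q,q')$ stay in a compact subset of $O$, with $hph^{\mathsf T}=cq$ and $hp'h^{\mathsf T}=c'q'$. The two functions defining $O$ are invariant, so $c^{n-1}c'$ and $cc'^{\,n-1}$ are bounded above and below. As $n\geqslant3$, so are $c$ and $c'$. Since $\det(p+p')\geqslant\tr(\adj(p)p')$ is bounded below and $h(p+p')h^{\mathsf T}=cq+c'q'$, the element $h$ is bounded. This proves properness.

For the Dirac means at symmetries $\gamma,\gamma'$, the left hand side equals
\begin{equation}\label{eq:pairs}
\int_H\Big(\int_HF(ho,hko)\,dh\Big)\,\varphi\big(x_0\,\sigma_k\gamma^{-1}\gamma'(x_0)\big)\,dk,
\end{equation}
and the last factor is a probability density. The general case follows because $\varphi(ab)=\varphi(a^{1/2}ba^{1/2})$ is affine and $\sigma$-weakly lower semicontinuous in each of the positive variables $a,b$.
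\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:taut} for $n\geqslant3$]
We argue by induction on $n$; by Corollary \ref{cor:tracial}, only tracial couplings have to be treated at each step. Let $a_t=\diag(e^t,\dots,e^t,e^{-(n-1)t})$. Let $Q\leqslant G$ be the stabilizer of the hyperplane $\eta_0=\mb P(\mb R^{n-1})$, and let $U$ be its unipotent radical. Choose an invariant mean on $\mb R$ concentrated at $+\infty$, and let $\m$ be its image under $t\mapsto\beta_{a_t}$.

The observable $\Theta_\m$ is fixed by every $a_t$. It is also fixed by $u\in U$. Indeed, $a_{-t}ua_t\to e$ and $\beta$ is continuous on $L^1(\mc M)$, so $\beta_u\Theta_\m(f)$ and $\Theta_\m(f)$ agree in every bounded state. For $f\in C_c(H)_+$ the element $x=\Theta_\m(f)$ has finite trace, so it is $G$-fixed by Howe--Moore. Then $f'\mapsto\int f'(h)\sigma_h(x)\,dh$ is a $G$-fixed observable on $H$, and $x=0$ by (C2).

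By Proposition \ref{prop:blocks}, $\Theta_\m$ is therefore carried by $\Sigma_{\{1\}}\cup\Sigma_{\{n-1\}}$. The masses of these strata are $a_t$-fixed elements of $\mc A$, hence scalars. After composing $\sigma$ with the transpose-inverse automorphism if necessary, we may assume that the second mass is positive. Restricting and normalizing, we get an observable $\Theta$ of mass $1$ on $Y$. Its push-forward $\Phi$ to $\mb P^*$ is fixed by $U$ and, by Lemma \ref{lem:independent}, by the centralizer of $(a_t)$. So it is fixed by $Q$.

\begin{Claim}\label{claim:Phi}
The observable $\Phi$ is sharp, and it is not fixed by $G$.
\end{Claim}
\begin{proof}[Proof of Claim]
Let $\Xi=\{r_1=r_{n-1}=0\}\subset\bar H$. As $\m'$ runs over all means on $\{\beta_{a_t}:t\in\mb R\}$, the probability measures $\varphi(x_0\Theta_{\m'}(\cdot))$ form a compact set. None of them charges the closed set $\Xi$, by Proposition \ref{prop:blocks}. So for $\varepsilon>0$ there is a neighbourhood $\Xi_\varepsilon$ of $\Xi$ to which all of them give mass at most $\varepsilon$.

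Let $K,K'\subset Y$ be compact with disjoint images in $\mb P^*$. Suppose that $h_i,h_i'\in H$ converge projectively to matrices $b,b'$ of rank $n-1$ with distinct ranges. Then $h_i^{-1}h_i'$ and its inverse converge projectively to $\adj(b)b'$ and $\adj(b')b$, which have rank one. Hence, if $f,f'\colon\mc P\to[0,1]$ equal $1$ on $K,K'$ and are supported close enough to these sets, then $f(ho)f'(hko)\neq0$ forces $k\in\Xi_\varepsilon$. By properness, the inner integral in \eqref{eq:pairs} is bounded by a constant $C$ independent of $\varepsilon$. So \eqref{eq:pairs} and semicontinuity give $\varphi(\Theta_\m(f)\Theta_\m(f'))\leqslant C\varepsilon$. Thus $\Theta(K)\Theta(K')=0$, and $\Phi$ is sharp.

The function $\omega(\beta_g\Theta(\kappa_J))$ of Lemma \ref{lem:coefficient} is a positive constant along $g=a_t$. If $\Phi$ were $G$-fixed, that lemma would give a nonzero $G$-fixed observable on $Y$, contradicting (C2).
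\end{proof}

Let $\mc D$ be the von Neumann algebra generated by the ranges of the $\beta_q\Theta$, $q\in Q$. All these observables push forward to the sharp observable $\Phi$, so they are $C(\mb P^*)$-bimodular and $\Phi$ is central in $\mc D$. The algebra $\mc D$ is fixed by $(a_t)U$, hence $\mc D^H=\mb C$. Let $\mc E$ be the fibre of $\mc D$ over $\eta_0$ given by (F2). Evaluating $\Theta$ gives an equivariant positive map $\vartheta\colon C_0(Y_{\eta_0})\to\mc E$ of mass $1$, where $Y_{\eta_0}$ is the space of conformal structures on $\eta_0$. The ranges of the maps $\beta_q\vartheta$ generate $\mc E$. So the stabilizer of $\eta_0$ in $H$ acts on $\mc E$ through $S=\PGL_{n-1}(\mb R)$, and $\mc E^S=\mb C$. For a suitably normalized $f\in C_c(Y_{\eta_0})_+$ we have $\int_S\sigma_s(\vartheta(f))\,ds=1$. An $L_2$-fixed observable in $\mc E$ on the full flags of $\eta_0$ would induce one in $\mc D$ on $B$. Thus $\mc E$, with the actions of $S$ and $L_{n-1}$, is a coupling.

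By induction and (F1), $\mc E=L^\infty(S)$. The group $Q$ acts on it through a homomorphism to $S$ which is trivial on $U$. This homomorphism is determined by its restriction to $L_{n-1}$, whose image has trivial centralizer. So it is the natural one or its transpose-inverse. We call these the \emph{direct} and the \emph{dual} case; for $n=3$ they are conjugate, and we choose the first.

For a hyperplane $\eta$, let $\mc F_\eta$ be the space of projective embeddings $\phi\colon\eta\to\mb P$ in the direct case, and of projective embeddings of the dual space of $\eta$ in the dual case. We have shown that $\mc D=L^\infty(\mc F_{\eta_0})$. Translating by $G$, we obtain sharp observables $P_\eta$ on $\mc F_\eta$ with
\[
\beta_gP_\eta(E)=P_{g\eta}(Eg^{-1}).
\]
Let $\Phi_\eta$ be the push-forward of $P_\eta$ under $\phi\mapsto\operatorname{im}\phi$. By Claim \ref{claim:Phi} and $2$-transitivity, the $\Phi_\eta$ are pairwise distinct. Evaluating $\vartheta$ at the identity of $S$ gives a probability measure $\nu$ on $Y_{\eta_0}$ with $\Theta(f)=P_{\eta_0}(f^\nu)$, where $f^\nu(\phi)=\int f(\phi y)\,d\nu(y)$. A similar formula expresses $\beta_g\Theta$ through $P_{g\eta_0}$.

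Fix distinct hyperplanes $\eta,\eta'$, and let $\mc O\subset\mc F_\eta\times\mc F_{\eta'}$ be the set of pairs with distinct images.

\begin{Claim}\label{claim:off}
We are in the direct case. If $K\times K'\subset\mc O$ is compact and contains no pair $(\phi,\phi')$ which agrees on $\eta\cap\eta'$, then $P_\eta(K)P_{\eta'}(K')=0$.
\end{Claim}
\begin{proof}[Proof of Claim]
Let $K\times K'\subset\mc O$ be any compact rectangle. There are $f,f'\in C(\mc P)_+$ with $f^\nu\geqslant1$ on $K$, $f'^{\,\nu}\geqslant1$ on $K'$ and $f\otimes f'$ supported in $O$. By Lemma \ref{lem:pairs}, $P_\eta(K)P_{\eta'}(K')\in L^2(\mc M)$. The joint spectral measures of these vectors, for $P_\eta$ acting on the left and $P_{\eta'}$ on the right, define a Radon measure $\mu$ on $\mc O$ with
\[
\mu(K\times K')=\|P_\eta(K)P_{\eta'}(K')\|_2^2.
\]
It is invariant under $H$ and under the stabilizer of $(\eta,\eta')$ in $G$. It is not zero, because $\Phi_\eta\neq\Phi_{\eta'}$.

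The unimodular group $H$ acts properly on $\mc O$, so $\mu$ descends to a measure $\bar\mu$ on $H\backslash\mc O$, again invariant under the stabilizer. This measure is finite. To see it, choose a continuous $F\geqslant0$ on $O$ with $\int_HF(h\,\cdot)\,dh=1$, and write it as a countable sum $\sum f_i\otimes f_i'$ of positive terms supported in $O$. The function $\sum f_i^\nu\otimes f_i'^{\,\nu}$ has integral $1$ along each $H$-orbit in $\mc O$, and its $\mu$-integral is finite by Lemma \ref{lem:pairs}.

By Poincar\'e recurrence, a finite measure invariant under an algebraic action of a unipotent one-parameter group is carried by the fixed points. Let $W\subset\mb R^n$ be the subspace underlying $\eta\cap\eta'$. The stabilizer of $(\eta,\eta')$ contains $G'=\SL(W)\ltimes\mathrm{Hom}(\mb R^n/W,W)$, which is generated by such groups. To a pair $(\phi,\phi')$ attach the preimages of $\operatorname{im}\phi\cap\operatorname{im}\phi'$ under $\phi$ and $\phi'$; they depend only on its $H$-orbit. In the dual case the first preimage corresponds to a point of $\eta$. But then $n\geqslant4$ and $G'$ fixes no point of $\eta$, so this case is impossible. In the direct case the preimages are hyperplanes of $\eta$ and $\eta'$, and the only $G'$-fixed ones are equal to $\eta\cap\eta'$. So $\mu$-almost everywhere $\phi^{-1}\phi'$ defines an element of $\PGL(W)$. Almost everywhere it must commute with $\SL(W)$, and hence it is the identity.
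\end{proof}

For $p\in\eta$, let $\Psi_{p,\eta}$ be the push-forward of $P_\eta$ to $\mb P$ under $\phi\mapsto\phi(p)$.

\begin{Claim}
For $p\in\eta\cap\eta'$ we have $\Psi_{p,\eta}=\Psi_{p,\eta'}$.
\end{Claim}
\begin{proof}[Proof of Claim]
We may assume that $\eta=\eta_0$. Write $\Psi=\Psi_{p,\eta}$ and $\Psi'=\Psi_{p,\eta'}$, and let $f,f'\in C(\mb P)_+$ have disjoint supports. By Claim \ref{claim:off}, the operator $y=\Psi(f)\Psi'(f')^{1/2}$ satisfies $\Phi_\eta(D)y\Phi_{\eta'}(D')=0$ for all disjoint $D,D'\subset\mb P^*$. So it intertwines $\Phi_{\eta'}$ with $\Phi_\eta$. Consequently $x(f,f')=yy^*$ commutes with $\Phi_\eta$, and
\begin{equation}\label{eq:local}
\Phi_\eta(D)\,x(f,f')=\Phi_\eta(D)\Psi(f)\cdot\Phi_{\eta'}(D)\Psi'(f')\cdot\Phi_\eta(D)\Psi(f).
\end{equation}
We have to show that $x(f,f')=0$.

Let $T$ be the stabilizer of $\eta'$ in $(a_t)U$, a noncompact group, and let $\tilde{\mc D}$ be the commutant of $\Phi_\eta$ in $\mc M^T$. It contains $\mc D$ and $x(f,f')$, and $\tilde{\mc D}^H=\mb C$. Let $\tilde{\mc E}$ be its fibre over $\eta$. Letting $D$ shrink to $\eta$ in \eqref{eq:local}, we see that the value of $x(f,f')$ in $\tilde{\mc E}$ depends only on $f|_\eta$ and $f'|_\eta$. So this value is fixed by the pointwise stabilizer of $\eta$ in $H$. The algebra of such fixed points carries an ergodic action of $S$ and contains $\mc E$, so it equals $\mc E$ by (F1). Applying this to all $H$-translates of $(f,f')$, we find that $x(f,f')\in\mc D$.

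Thus $x(f,f')$ is a continuous function on $\mc F_\eta$. Consider its value at the inclusion $\eta\to\mb P$. Since $x(ff_1,f')=\Psi(f_1)x(f,f')\Psi(f_1)$, this value has the form $f(p)^2\nu_0(f')$ for a finite measure $\nu_0$ on $\mb P\setminus\{p\}$. Let $u\in G$ be a transvection with center $p$. It preserves $p$, $\eta$ and $\eta'$, so $\beta_u$ fixes $x(f,f')$. Moreover, $\sigma_u\beta_u$ does not change values at the inclusion. Hence $\nu_0$ is invariant under all these transvections. Their only common fixed point is $p$, so $\nu_0=0$. By $H$-equivariance, $x(f,f')=0$.
\end{proof}

We can now write $\Psi_p=\Psi_{p,\eta}$, so that $\beta_g\Psi_p=\Psi_{gp}$. Any two points lie in a hyperplane, so all the $\Psi_p$ commute. They generate an algebra $L^\infty(\Omega)$ which contains the ranges of all $P_\eta$, and they correspond to $H$-equivariant maps $\psi_p\colon\Omega\to\mb P$. For $\eta\neq\eta'$, the subset of $\Omega$ where the images of $\eta$ and $\eta'$ coincide is invariant under $H$ and under a noncompact subgroup of $G$. It is not conull, so it is null.

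Therefore, for almost every $w\in\Omega$, the map $p\mapsto\psi_p(w)$ on rational points restricts to a projective embedding on each rational hyperplane, and sends distinct hyperplanes to distinct hyperplanes. It thus maps the standard projective frame to a frame, and agrees on it with a unique $\psi(w)\in H$. Every rational point is obtained from the frame by repeatedly spanning and intersecting hyperplanes. So $\psi_p(w)=\psi(w)p$ for all rational $p$.

The map $\psi$ defines a sharp observable $P$ on $H$. Its push-forward under $h\mapsto hp$ is $\Psi_p$ for rational $p$, and by continuity for all $p$. Now $\beta_g\Psi_p=\Psi_{gp}$ gives $\beta_gP(E)=P(Eg^{-1})$. Undoing the possible change of $\sigma$ introduces the transpose-inverse, and the proof is complete.
\end{proof}

\section{Regular subfactors}

In this section $n\geqslant3$, $\Gamma<\PSL_n(\mb R)$ is a lattice, and $M=L\Gamma$, with canonical unitaries $u_g$. The group $\Gamma$ is icc and has property (T). We use three known theorems.

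\begin{enumerate}
\item[(R1)] A non-atomic probability measure on $\Gamma\backslash\PSL_n(\mb R)$ which is invariant under a finitely generated Zariski dense subgroup is the Haar measure \cite[Th\'eor\`eme 1.1]{BQ}.
\item[(R2)] If $\Gamma\curvearrowright X$ is a mixing probability measure preserving action and $N\subseteq L\Gamma$ is diffuse, then $N'\cap(L^\infty(X)\rtimes\Gamma)\subseteq L\Gamma$ \cite[Theorem 3.1]{Po}.
\item[(R3)] Every extremal character of $\Gamma$ is finite-dimensional or equal to $\delta_e$ \cite{Pe}, \cite[Theorem C]{BH}.
\end{enumerate}
By property (T) there are only countably many finite-dimensional extremal characters. So (R3) shows that a representation of $\Gamma$ generating a finite von Neumann algebra either has a nonzero finite-dimensional subrepresentation or is contained in a multiple of the regular one.

\begin{Thm}\label{thm:crossed}
If $M$ is a cocycle crossed product $N\rtimes\Lambda$, then $N$ is finite-dimensional or $\Lambda$ is finite.
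\end{Thm}
\begin{proof}
The group $\Lambda$ acts ergodically on the center of $N$ and preserves the trace. So $N$ is either finite-dimensional or diffuse. Assume for a contradiction that $N$ is diffuse and $\Lambda$ is infinite.

Let $v_\lambda\in L\Lambda$ be the canonical unitaries, let $p_\lambda$ be the projection of $\ell^2\Gamma$ onto $L^2(N)w_\lambda$, and put $V=\sum_\lambda p_\lambda\otimes v_\lambda$. Then $\pi(x)=V(x\otimes1)V^*$ is a trace preserving embedding $M\to M\vt L\Lambda$, with $\pi(xw_\lambda)=xw_\lambda\otimes v_\lambda$ for $x\in N$. We regard $\mc K=\ell^2\Gamma\otimes\ell^2\Lambda$ as an $M$-bimodule, with the left action $\pi$ and the standard right action on the first factor. It is generated by the $N$-central vectors $\delta_e\otimes\xi$. Since $N$ is diffuse, no nonzero subbimodule of $\mc K$ embeds into a multiple of the coarse bimodule.

Nor does $\mc K$ have a nonzero subbimodule of finite right dimension. The projection onto it would be a finite trace element of $M\vt B(\ell^2\Lambda)$ commuting with all $w_\lambda\otimes v_\lambda$. Applying $\tau\otimes\mathrm{id}$ would give a nonzero trace class operator commuting with all $v_\lambda$, which is impossible for infinite $\Lambda$.

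In particular $\Lambda$ is not amenable: otherwise F\o lner vectors $\delta_e\otimes\xi_k$ would be almost central, and property (T) would give a central vector. Divide $\Lambda$ by its amenable radical $\Lambda_0$ and replace $N$ by $N\rtimes\Lambda_0$. We may thus assume that $\Lambda$ is infinite and icc. If $y=\sum y_\lambda\otimes v_\lambda$ commutes with $\pi(M)$, then $\|y_\lambda\|_2$ is constant on conjugacy classes. So $y=y_e\otimes1$, and $y_e$ is central in $M$. Hence
\begin{equation}\label{eq:ergodic}
\pi(M)'\cap(M\vt L\Lambda)=\mb C.
\end{equation}

Let $\Gamma\times\Gamma$ act on $\mc M_0=B(\ell^2\Gamma)\vt L\Lambda$ by $(g,\gamma)\mapsto\Ad(\pi(u_g)\rho_\gamma)$, where $\rho$ is the right regular representation. Induce this action to $\PSL_n(\mb R)\times H$. We obtain an algebra $\mc M$ with commuting actions $\beta$ of $G$ and $\sigma$ of $H$. The algebra $\mc A$ is induced from the action $\Ad\pi$ on $M\vt L\Lambda$. So it has a $G$-invariant faithful normal tracial state, and (C1) follows from \eqref{eq:ergodic}. The subalgebra $\ell^\infty\Gamma\subset\mc M_0$ induces an $H$-equivariant copy of $L^\infty(H)$, which provides $x_0$, and $\varphi$ is the trace induced from $\mathrm{Tr}\otimes\tau$. In the same way $V(\ell^\infty\Gamma)V^*$ induces a $G$-equivariant copy of $L^\infty(\PSL_n(\mb R))$. Since $L_2$ is not amenable, it preserves no state on $\mc M$, and Lemma \ref{lem:amenable} gives (C2).

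We apply Theorem \ref{thm:taut} and evaluate the resulting homomorphism $C_0(H)\to\mc M$ at the identity. This yields a projection valued measure $P_0$ on $H$, with values in $\mc M_0$ and total mass $1$, such that
\[
\Ad(\pi(u_g)\rho_\gamma)\,P_0(E)=P_0(\gamma E\alpha(g)^{-1}).
\]
On left $\Gamma$-invariant sets $P_0$ takes values in $M\vt L\Lambda$. Composing with the trace gives an $\alpha(\Gamma)$-invariant probability measure $\nu$ on $\Gamma\backslash H$, ergodic by \eqref{eq:ergodic}. By (R1), either $\nu$ is the Haar measure on a connected component or it is carried by a finite orbit.

In the first case the action on $(\Gamma\backslash H,\nu)$ is essentially free and mixing. So $L^\infty(\Gamma\backslash H,\nu)$ and $\pi(M)$ generate a copy $\mc Q\subseteq M\vt L\Lambda$ of the crossed product. The algebra $1\otimes L\Lambda$ commutes with $\pi(N)$, so $E_{\mc Q}(1\otimes L\Lambda)\subseteq\pi(M)$ by (R2). But $\pi(M)(1\otimes L\Lambda)$ spans a dense subspace of $M\vt L\Lambda$. Hence $\mc Q=\pi(M)$, which is absurd.

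In the second case $e=P_0(\{h\})\neq0$ for some $h\in H$. The stabilizer of $h$ in $\Gamma\times\Gamma$ is the graph $\Gamma_0$ of an isomorphism between finite index subgroups. The $\rho$-conjugates of $e$ are pairwise orthogonal, so $(\mathrm{Tr}\otimes\tau)(e)\leqslant1$. Thus the representation of $\Gamma_0$ on $e\mc K$ generates a finite von Neumann algebra, and (R3) applies to it. The subbimodule generated by $e\mc K$ is, as a representation of $\Gamma\times\Gamma$, induced from $e\mc K$. A finite-dimensional subrepresentation of $e\mc K$ would induce a subbimodule of finite right dimension. If instead $e\mc K$ is contained in a multiple of the regular representation, the induced bimodule embeds into a multiple of the coarse one. Both possibilities were excluded above.
\end{proof}

For the next proof we need the following case of \cite[Theorem 1.2 and Section 2]{OA}. Let $\Pi=\Gamma\times\Gamma$. Every $L\Pi$-bimodule of finite left and right dimension is contained in a finite direct sum of \emph{models}. A model is a bimodule which, as a representation of $\Pi\times\Pi$, is induced from a finite-dimensional representation of the graph of an isomorphism $\delta$ between finite index subgroups of $\Pi$.

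\begin{Thm}\label{thm:regular}
Every infinite-dimensional regular subfactor $N\subseteq M$ has finite index.
\end{Thm}
\begin{proof}
Put $N^c=N'\cap M$ and $N_1=N\vee N^c\cong N\vt N^c$. Let $\Lambda$ be the quotient of the normalizer of $N$ by $\mc U(N)\mc U(N^c)$, the subgroup of unitaries inducing inner automorphisms of $N$. If $u$ induces an outer automorphism $\theta$, then every slice $y\in N$ of $E_{N_1}(u)$ satisfies $yx=\theta(x)y$ for $x\in N$. So $E_{N_1}(u)=0$. It follows that $\Lambda$ is countable and $M=N_1\rtimes\Lambda$. By Theorem \ref{thm:crossed}, $\Lambda$ is finite. It acts ergodically on the center of $N^c$, which is therefore finite-dimensional. It remains to show that $N^c$ itself is finite-dimensional.

Otherwise there is a minimal central projection $z\in N^c$ such that $P_1=Nz$ and $P_2=N^cz$ are II$_1$ factors. The subfactor $P=P_1\vt P_2\subseteq zMz$ has finite index. Let $\theta$ be the automorphism of $P\vt P$ exchanging the two copies of $P_1$. The $L\Pi$-bimodule
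\[
L^2(M\vt M)(z\otimes z)\otimes_{P\vt P}{}_\theta\,(z\otimes z)L^2(M\vt M)
\]
has finite left and right dimension. Its canonical vector $\xi\neq0$ satisfies
\[
(x_1\otimes1)\xi=\xi(1\otimes x_1),\qquad(x_2\otimes1)\xi=\xi(x_2\otimes1),\qquad x_i\in P_i,
\]
and so does its component in every model.

Consider a model with isomorphism $\delta$. The images under $\delta$ of the intersections of its domain with $\Gamma\times1$ and with $1\times\Gamma$ are commuting infinite normal subgroups of its range. By Borel density, the first of them lies in $\Gamma\times1$ or in $1\times\Gamma$. In the former case the normal subgroup $(\Gamma\times1)\times(1\times\Gamma)$ of $\Pi\times\Pi$ meets the graph trivially. Then the model is a multiple of the coarse $(M\otimes1)$-$(1\otimes M)$-bimodule. In the latter case it is, in the same way, a multiple of the coarse $(M\otimes1)$-$(M\otimes1)$-bimodule. Since $P_1$ and $P_2$ are diffuse, the component of $\xi$ vanishes in either case. This contradicts $\xi\neq0$.
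\end{proof}

\section{Some examples}

We close by illustrating the scope of Theorems \ref{A} and \ref{B}.

\begin{Ex}
Let $M=L(\PSL_n(\mb Z))$ with $n\geqslant3$. Both alternatives occur. Every congruence subgroup which is normal gives a regular subfactor of finite index, and every unital matrix subalgebra is a regular subfactor of infinite index. By Theorem \ref{A}, $M$ is not of the form $L^\infty(X)\rtimes\Lambda$ for any probability measure preserving action on a non-atomic space, whether free or not.
\end{Ex}

\begin{Ex}
Let $D$ be a central division algebra of degree $n\geqslant3$ over $\mb Q$ which splits over $\mb R$. The elements of reduced norm one in an order of $D$ give a cocompact lattice in $\PSL_n(\mb R)$. It has no nontrivial unipotent elements. Both theorems apply to it, since the unipotent groups in the proof are taken in the ambient Lie group.
\end{Ex}

\begin{Ex}
The assumption $n\geqslant3$ is necessary. The free group $\mb F_2$ is a lattice in $\PSL_2(\mb R)$, and its commutator subgroup gives an irreducible regular subfactor of infinite index in $L\mb F_2$.
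\end{Ex}

\end{document}
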